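\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Analytic proof of robust chaos and universal dynamics in the Kuramoto model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the classical Kuramoto model, in which the coupling is sinusoidal, uniform and all-to-all, and only the natural frequencies can be chosen. We prove that, for all sufficiently large numbers of oscillators, there is an open set of frequencies for which almost every trajectory has a positive Lyapunov exponent. For another open set, the model has a pseudohyperbolic discrete Lorenz attractor. Both facts follow from a universality theorem: every smooth flow on a closed manifold occurs, up to a change of time and an arbitrarily small periodic perturbation, on an invariant manifold which attracts almost all trajectories. The attractors survive in the continuum limit and are visible in the order parameter. In particular, the Ott-Antonsen equations have chaotic attractors.
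\end{abstract}

\section{Introduction and main results}\label{sec1}

Numerical experiments of Popovych, Maistrenko, and Tass \cite{PMT05,MPT05} revealed chaotic dynamics in the basic model of synchronization, the Kuramoto model \cite{K84}
\begin{equation}\label{KM}
\dot\theta_i=\omega_i+\frac KN\sum_{j=1}^N\sin(\theta_j-\theta_i),\qquad \theta_i\in\T=\R/2\pi\mathbb Z,\quad i=1,\dots,N.
\end{equation}
For the usual frequency distributions, the computed top Lyapunov exponent tends to zero as $N$ grows \cite{PMT05,CGP18}. Ott and Antonsen \cite{OA08} conjectured that chaos is also possible for $N=\infty$, when several communities of oscillators interact. Such collective chaos was later found numerically, both for communities with unequal couplings and phase lags \cite{BPM18} and for model \eqref{KM} with multimodal frequency distributions \cite{SG19}.

The rigorous theory of the model deals mainly with incoherent, locked, and partially locked states and their bifurcations, see e.g.\ \cite{C15,DFG18}. We know of no proof that \eqref{KM} has a chaotic attractor, either for some finite $N$ or in the continuum limit. The closest analytic results concern systems in which the form of the coupling can be adjusted. These are four identical phase oscillators whose coupling function has higher harmonics \cite{KKST25}, and diffusively coupled multidimensional units \cite{NPQT23}.

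Here we solve this problem for model \eqref{KM} itself, and show that the choice of frequencies alone can produce an approximation to any finite-dimensional dynamics. The model is invariant under a common rotation of all phases, and we always understand invariant manifolds and attractors modulo this rotation. Let $V$ be a smooth ($C^\infty$) vector field on a closed manifold $M$. We say that an invariant manifold {\it carries an $(r,\delta)$-copy of $V$} if it has $C^r$ coordinates $(p,\varphi)\in M\times\T$ in which $\dot\varphi>0$ and
\begin{equation}\label{copy}
\frac{dp}{d\varphi}=\tau\,\bigl(V(p)+V_1(p,\varphi)\bigr),\qquad \|V_1\|_{C^r}<\delta,
\end{equation}
with a constant $\tau\in(0,\delta)$. Our main result is the following

\begin{theorem}\label{th1}
Given $V$, an integer $r\ge1$, and $\delta>0$, there exists $N_0$ with the following property. For every $N\ge N_0$ and $K>0$, there is a non-empty open set of frequencies $\omega\in\R^N$ for which system \eqref{KM} has an exponentially stable invariant manifold carrying an $(r,\delta)$-copy of $V$. This manifold attracts Lebesgue almost every trajectory.
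\end{theorem}

Our argument resembles the strategy which Karatetskaia, Kazakov, Safonov, and Turaev \cite{KKST24} applied to the triple instability with $\mathbb Z_4$-symmetry (see also \cite{SST93}). One computes the normal form at a multiple instability and rescales it to a small perturbation of a model system. The robustness of the attractor of the model then gives an attractor of the original equations; we use this last step, with the same model, to obtain the Lorenz attractor.

System \eqref{KM} is locally a gradient system, so chaos cannot be born from its equilibria. We use periodic orbits instead. If $K=0$ and the frequencies are integers, then all orbits are periodic and all their multipliers equal $1$. In the normal form of this bifurcation, three groups of oscillators interact only if their frequencies form an arithmetic progression. Moreover, the middle group acts on the other two and feels no reaction. We build a set of frequencies whose progressions reproduce an arbitrary directed network, and we show that such networks approximate every flow.

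Two further ideas are borrowed. Hoppensteadt and Izhikevich \cite{HI99} used resonances to program a network in a globally coupled ensemble. They needed an external modulation of the coupling; in our construction its role is taken by oscillators of the autonomous system, which lock to each other by themselves. The approximation of a vector field by means of fast hidden units comes from the theory of neural networks \cite{FN93,LLPS93} and from the method of realization of vector fields \cite{P02,V00}.

When $V$ is an Anosov flow or the Shimizu-Morioka system, Theorem \ref{th1} gives chaos without stability windows.

\begin{theorem}\label{th2}
Let $d_u\ge1$ and $K>0$. For all sufficiently large $N$, there are non-empty open sets $\Omega_1,\Omega_2\subset\R^N$ such that:

{\rm (1)} for $\omega\in\Omega_1$, system \eqref{KM} has positive topological entropy, and Lebesgue almost every trajectory has at least $d_u$ positive Lyapunov exponents;

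{\rm (2)} for $\omega\in\Omega_2$, the Poincar\'e map on a global cross-section has a pseudohyperbolic discrete Lorenz attractor.
\end{theorem}

In item (1) we mean that there is a $d_u$-dimensional space of tangent vectors whose non-zero elements grow, under the linearized flow, at least as fast as ${\rm const}\cdot e^{\chi t}$, with $\chi>0$ independent of the trajectory. Item (2) uses the computer-assisted theorem of \cite{CTZ18}. No other result of the paper depends on computations.

We now turn to the continuum limit
\begin{equation}\label{cont}
\dot\theta(\xi)=\omega(\xi)+K\,{\rm Im}\bigl(Ze^{-i\theta(\xi)}\bigr),\qquad Z=\int_0^1e^{i\theta(\xi)}d\xi,\qquad \xi\in[0,1].
\end{equation}
Here $Z$ is the order parameter, and the frequency distribution $g$ is the law of the measurable function $\omega(\xi)$. The joint law of $(\theta,\omega)$ solves the kinetic Kuramoto equation, and \eqref{KM} is the restriction of \eqref{cont} to step functions. If $g$ is a mixture of Lorentzian distributions with centers $\omega_a$, masses $m_a$, and half-width $\Delta$, then the kinetic equation has the exact reduction \cite{OA08}
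\begin{equation}\label{OA}
\dot z_a=(i\omega_a-\Delta)z_a+\frac K2\bigl(Z-\bar Zz_a^2\bigr),\qquad Z=\sum_am_az_a,\qquad |z_a|<1.
\end{equation}

\begin{theorem}\label{th3}
Given $V$, $\delta>0$, and $K>0$, there exist finitely many disjoint intervals $J_a$ with centers $\omega_a$, masses $m_a>0$ with $\sum m_a=1$, and $\delta_1>0$, such that an asymptotically stable invariant manifold carrying a $(1,\delta)$-copy of $V$ exists:

{\rm (1)} in system \eqref{cont} with the uniform metric, and in system \eqref{KM} with any $N$, whenever the distribution $g$ of the frequencies is supported in $\bigcup J_a$ and $|g(J_a)-m_a|<\delta_1$ for all $a$;

{\rm (2)} in the Ott-Antonsen system \eqref{OA}, whenever $0<\Delta<\delta_1$.

\noindent In both cases, a solution on this manifold is determined by the values of $Z(t)$ on a time interval of fixed length.
\end{theorem}

Thus, collective chaos occurs for smooth frequency densities, and the conjecture of Ott and Antonsen holds even with equal couplings and no phase lags. Item (1) also applies, almost surely for all large $N$, to frequencies sampled independently from a fixed smooth density. For an Anosov field $V$, the positive Lyapunov exponents on the attractor are then bounded away from zero as $N\to\infty$.

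The distributions we construct have many peaks, and we do not estimate $N_0$. In particular, we say nothing about the attractors observed in \cite{MPT05} for small $N$.

\section{Principal invariant manifolds}\label{sec2}

The proof consists of several successive reductions to invariant manifolds. This section introduces a property which is preserved by each of them.

Let $\Phi^t$ be a $C^r$ flow, or the iterates of a $C^r$ diffeomorphism, on a closed manifold $Q$. A closed invariant submanifold $\Sigma$ is {\it normally hyperbolic of order $r$} if its normal bundle $T_\Sigma Q/T\Sigma$ has a continuous invariant splitting $N^s\oplus N^u$ and, for some $C$ and $\lambda>r\beta\ge0$,
$$
\|D\Phi^t|_{N^s}\|+\|D\Phi^{-t}|_{N^u}\|\le Ce^{-\lambda t},\qquad \|D\Phi^{\pm t}|_{T\Sigma}\|\le Ce^{\beta t}\qquad (t\ge0).
$$
We use the following results of \cite{F71,HPS77}. The manifold $\Sigma$ is $C^r$. It has a neighborhood in which the maximal invariant set of any $C^r$-close system is a normally hyperbolic manifold of the same type, $C^r$-close to $\Sigma$. In a smooth family of systems, this manifold is jointly $C^r$ in the point and the parameters. The points which tend to $\Sigma$ form a countable union of $C^1$ submanifolds of codimension $\dim N^u$.

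We also use standard properties of the chain recurrent set \cite{C78,H95}. It is invariant, contains all $\omega$-limit sets, and depends upper semicontinuously on the system. It is the same for a flow and for its time-$T$ maps, and the restriction of the system to this set is again chain recurrent. If a function increases strictly along all non-stationary orbits and takes finitely many values at the equilibria, then only the equilibria are chain recurrent.

\begin{definition}\label{def1}
An invariant manifold $\Sigma$ is principal of order $r$ if:
\begin{itemize}
\item[$(1)$] it is normally hyperbolic of order $r$, with $N^u=0$;
\item[$(2)$] the chain recurrent set lies in a finite disjoint union $\Sigma\cup\Sigma_1\cup\dots\cup\Sigma_l$, where each $\Sigma_i$ is normally hyperbolic of order $1$, with $N^u\neq0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem1}
{\rm (a)} A principal manifold of a flow attracts almost every trajectory.

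{\rm (b)} A principal manifold of order $r$ persists, as a principal manifold of order $r$, under $C^r$-small perturbations.

{\rm (c)} If $\Sigma$ is principal of order $r$, and $\Sigma'\subset\Sigma$ is principal of order $r$ for the restriction of the system to $\Sigma$, then $\Sigma'$ is principal of order $r$ in $Q$.

{\rm (d)} Let a smooth field $Y$ on $Q$ have a principal manifold $\Sigma=\iota(M)$ of order $r+1$, where $\iota$ is a $C^{r+1}$ embedding. If $\gamma>0$ and $\|Y_1\|_{C^{r+1}}$ are small, then the flow on $Q\times\T$ defined by
$$
\frac{dy}{d\varphi}=\gamma\,\bigl(Y(y)+Y_1(y,\varphi)\bigr)
$$
has a principal manifold of order $r+1$, which is the maximal invariant set in a fixed neighborhood of $\Sigma\times\T$. In suitable coordinates $(p,\varphi)$ on it, $dp/d\varphi=\gamma\,(\iota^*Y+o(1))$, where $o(1)$ tends to zero in $C^r$ as $\gamma+\|Y_1\|_{C^{r+1}}\to0$.
\end{lemma}

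\begin{proof}
(a) An $\omega$-limit set is connected, so it lies in $\Sigma$ or in one of the $\Sigma_i$. The points tending to $\Sigma_i$ form a set of measure zero.

(b) The chain recurrent set of the perturbed system lies in small disjoint neighborhoods of $\Sigma$ and the $\Sigma_i$. Being invariant, it lies in the continuations of these manifolds.

(c) The part of the chain recurrent set which lies in $\Sigma$ is open and closed in this set, so it is chain recurrent for the restriction to $\Sigma$. Therefore, it is contained in $\Sigma'$ and the accompanying manifolds $\Sigma'_i\subset\Sigma$. These are normally hyperbolic in $Q$, with the same $\dim N^u$, because the additional normal directions are contracted at a rate which exceeds $r$ times the growth rate on $T\Sigma$.

(d) The map over the time $2\pi\lfloor1/(2\pi\gamma)\rfloor$ tends, in $C^{r+1}$, to the product of the time-one map of $Y$ and the identity map of $\T$. The manifold $\Sigma\times\T$ is principal for this product, so (b) applies. The continued manifolds are locally maximal for the map, hence they are invariant under the flow. Choose a $C^{r+1}$ map $\Pi$ from a neighborhood of $\Sigma$ to $M$ such that $\Pi\circ\iota={\rm id}$, and put $p=\Pi(y)$. The continued principal manifold is $y=\iota_1(p,\varphi)$, where $\iota_1$ is $C^{r+1}$-close to $\iota$. On it, $dp/d\varphi=\gamma\,D\Pi(y)(Y+Y_1)$, which gives the claim.
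\end{proof}

\begin{definition}\label{def2}
A family $\mathcal F$ of smooth vector fields on closed manifolds realizes a smooth field $V$ on $M$ if, for every $r\ge1$ and $\delta>0$, there exist $Y\in\mathcal F$, a constant $c>0$, and a $C^{r+1}$ embedding $\iota$ of $M$ onto a principal manifold of order $r+1$ of $Y$, such that $\|c^{-1}\iota^*Y-V\|_{C^r}<\delta$.
\end{definition}

The set of fields on $M$ realized by $\mathcal F$ is clearly closed in $C^\infty$. Realization is also transitive: {\it if $\mathcal F$ realizes every member of $\mathcal G$, and $\mathcal G$ realizes $V$, then $\mathcal F$ realizes $V$.} Indeed, take $Y\in\mathcal G$ as in the definition. By Lemma \ref{lem1}(b), all fields sufficiently $C^{r+1}$-close to $Y$ have the same property. One of them occurs, up to a constant factor, on a principal manifold of order $r+2$ of a member of $\mathcal F$. It remains to apply Lemma \ref{lem1}(c).

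\section{Normal form at the complete resonance}\label{sec3}

In this section, we reduce the Kuramoto model with small $K$ and nearly integer frequencies to an explicit autonomous system.

Let $A\subset\mathbb Z$ be a finite set containing $0$ and $1$, and let $m_a\ge0$ be masses attached to its elements. For $y\in\T^A$, put
\begin{equation}\label{Ra}
R_a(y)=\sum_{\substack{b,c\in A,\ b\ne a\\ a+c=2b}}\frac{m_bm_c}{2(a-b)}\,\cos(y_a+y_c-2y_b).
\end{equation}
Thus, a three-term arithmetic progression in $A$ contributes to $R_a$ only if $a$ is one of its ends. We call
\begin{equation}\label{res}
\dot y_a=s_a+R_a(y)-(1-a)R_0(y)-aR_1(y),\qquad a\in A\setminus\{0,1\},\qquad y_0=y_1=0,
\end{equation}
a {\it resonant system}. Here the $s_a$ are arbitrary real constants.

Suppose that $m_a=N_a/N$, where the $N_a$ are positive integers with sum $N$. Divide the oscillators into groups $I_a$ of sizes $N_a$, and write $a_i=a$ for $i\in I_a$. Put $s_0=s_1=0$ and
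\begin{equation}\label{par}
K=\eps,\qquad \omega_i=a+\eps^2(s_a-k_a)\ \ \text{for } i\in I_a,\qquad k_a=\sum_{b\ne a}\frac{m_b(m_a+m_b)}{2(b-a)}.
\end{equation}

\begin{proposition}\label{prop1}
Let all $N_a$ be odd, and let the field $Y$ given by \eqref{res} have a principal manifold $\iota(M)$ of order $r+1$. Then, for all small $\eps>0$, system \eqref{KM}, \eqref{par} has a smooth angular coordinate $\varphi$, invariant under the common rotation, such that $\dot\varphi=1+O(\eps)$ everywhere. With $\varphi$ taken as time, the system has a principal manifold of order $r+1$ on which
$$
\frac{dp}{d\varphi}=\eps^2\bigl(\iota^*Y(p)+o(1)\bigr),
$$
where $o(1)\to0$ in $C^r(M\times\T)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Write the system as $\dot\theta_i=a_i+\eps f_i(\theta)+\eps^2(s_{a_i}-k_{a_i})$. Let $\mathcal L=\sum a_i\,\partial/\partial\theta_i$, and denote by $\langle\cdot\rangle$ the average over the $2\pi$-periodic flow of $\mathcal L$. Define trigonometric polynomials $u,v$ with zero average by
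$$
\mathcal Lu=f-\langle f\rangle,\qquad \mathcal Lv=F-\langle F\rangle,\qquad\text{where } F=Df\,u-Du\,\langle f\rangle.
$$
The substitution $\theta=\vartheta+\eps u(\vartheta)+\eps^2v(\vartheta)$ gives
\begin{equation}\label{nf}
\dot\vartheta_i=a_i+\eps\langle f_i\rangle+\eps^2\bigl(s_{a_i}-k_{a_i}+\langle F_i\rangle\bigr)+O(\eps^3),
\end{equation}
where the remainder is $O(\eps^3)$ along with its derivatives. The substitution commutes with the common rotation and with permutations inside the groups. In particular, it preserves the invariant {\it cluster torus} $\mathcal S$, on which the phases in each group $I_a$ have a common value $\vartheta_a$.

Choose $i_0\in I_0$ and $i_1\in I_1$. As coordinates modulo the rotation, take
$$
\varphi=\vartheta_{i_1}-\vartheta_{i_0},\qquad \zeta_i=\vartheta_i-\vartheta_{i_0}-a_i\varphi\quad(i\ne i_0,i_1).
$$
Then $\dot\varphi=1+O(\eps)$ and $d\zeta/d\varphi=\eps\,(G(\zeta)+O(\eps))$. Here $G$ is the quotient of the field $\langle f\rangle$ by the free action $\vartheta_i\mapsto\vartheta_i+t_0+a_it_1$ of $\T^2$.

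Let us show that the cluster torus is principal. The field $\langle f_i\rangle=N^{-1}\sum_{j\in I_{a_i}}\sin(\vartheta_j-\vartheta_i)$ is the gradient of $(2N)^{-1}\sum_a|S_a|^2$, where $S_a=\sum_{j\in I_a}e^{i\vartheta_j}$. It is a product over the groups, and each factor has two kinds of equilibria.

The first kind is given by $S_a=0$. Since $N_a$ is odd, the vectors $e^{i\vartheta_j}$ cannot all be collinear at such a point, so $dS_a$ has rank $2$. These equilibria therefore form a manifold of codimension $2$, and both normal eigenvalues are positive.

For the second kind, $n_+$ phases equal some $\psi$ and $n_-<n_+$ phases equal $\psi+\pi$. These equilibria form circles. Let $e$ be the vector with entries $\cos(\vartheta_j-\psi)=\pm1$. Up to the factor $1/N$, the linearization matrix is $ee^{T}-(n_+-n_-)\,{\rm diag}(e)$. For $n_-=0$, it has a simple zero eigenvalue and all other eigenvalues are negative. For $n_->0$, its eigenvalues are $0$ and $N_a$, both simple, and $\mp(n_+-n_-)$ with multiplicities $n_\pm-1$.

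Thus, the equilibria of $\langle f\rangle$ form finitely many normally hyperbolic manifolds, and only $\mathcal S$ has no unstable direction. These manifolds and the potential are $\T^2$-invariant. Hence the quotient of $\mathcal S$ is principal for $G$, of any order. By Lemma \ref{lem1}(d), system \eqref{nf} has a principal manifold of order $r+1$ near $\mathcal S$. This manifold contains the invariant torus $\mathcal S$ and has the same dimension, so the two coincide.

Now we compute the normal form on $\mathcal S$. There $\langle f\rangle=0$, and
$$
u_a=\sum_{c\ne a}\frac{m_c\cos(\vartheta_c-\vartheta_a)}{a-c},\qquad F_a=\sum_{b\ne a}m_b\cos(\vartheta_b-\vartheta_a)\,(u_b-u_a).
$$
The terms of $F_a$ which come from $u_b$ are
$$
\frac{m_bm_c}{b-c}\cos(\vartheta_b-\vartheta_a)\cos(\vartheta_c-\vartheta_b).
$$
Such a term has a non-zero average only if $c=a$ or $c=2b-a$. In the first case the average is $m_am_b/(2(b-a))$, and in the second case it is the corresponding term of \eqref{Ra}. The terms which come from $-u_a$ are
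$$
\frac{m_bm_c}{c-a}\cos(\vartheta_b-\vartheta_a)\cos(\vartheta_c-\vartheta_a).
$$
Here the average is non-zero only if $c=b$ or $c-a=a-b$. In the first case it is $m_b^2/(2(b-a))$. In the second case the terms $(b,c)$ and $(c,b)$ cancel. Therefore, $\langle F_a\rangle=k_a+R_a(\vartheta)$.

On $\mathcal S$, the coordinates $\zeta$ reduce to $y_a=\vartheta_a-(1-a)\vartheta_0-a\vartheta_1$, and $R_a(\vartheta)=R_a(y)$. So \eqref{nf} gives $dy/d\varphi=\eps^2(Y(y)+O(\eps))$. The proposition follows from Lemma \ref{lem1}(d),(c).
\end{proof}

\section{Directed networks inside the normal form}\label{sec4}

By a {\it network} we mean a system on $\T^n$ of the form
\begin{equation}\label{net}
\dot x_k=\sigma_k+\sum_{0\le j\le n,\ j\ne k}c_{kj}\cos(x_k-2x_j+\alpha_{kj}),\qquad k=1,\dots,n,\qquad x_0\equiv0,
\end{equation}
with arbitrary $\sigma_k\in\R$, $c_{kj}\ge0$, and $\alpha_{kj}\in\T$. The goal of this section is the following

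\begin{proposition}\label{prop2}
Resonant systems with positive masses realize every network. This remains true if the parity of the number of elements of $A$ is prescribed.
\end{proposition}

We first construct the set $A$. Put $D=16^{n+3}$, take an integer $L$ with $2^L\ge D^3$, and define
$$
\nu_j=2^L+16^{n+2}+16^{j+1}\quad(0\le j\le n),\qquad \ell_{kj}=2\nu_j-\nu_k\quad(k\ge1,\ j\ne k).
$$
Let $B$ be the set of these numbers. They are multiples of $16$ and lie in $(2^L,2^L+D)$. The frequency $\nu_k$ will carry the variable $x_k$, while $\ell_{kj}$ will provide the link from $x_j$ to $x_k$. For this to work, the phases of the elements of $B_0=B\setminus\{\nu_1,\dots,\nu_n\}$ must be locked at prescribed values.

For $a\ge2$, call $a^*=\lceil a/2\rceil$ the {\it parent} of $a$. It is the middle term of a progression whose ends are $a$ and one of the numbers $0,1$. Let $C$ consist of $0$, $1$, and all ancestors of the elements $\ell\in B_0$, that is, the numbers
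\begin{equation}\label{anc}
2^{L-i}+\bigl\lceil(\ell-2^L)/2^i\bigr\rceil,\qquad 1\le i\le L.
\end{equation}
If such a number is less than $D$, then $2^i>D$, so the number equals $2^{L-i}+1$. In particular, it differs from $4$ and is not divisible by $16$. We add the number $4$ to $C$ if this is needed to obtain the prescribed parity. Finally, put $A=B\cup C$ and $A_0=B_0\cup C$. The parent of every $a\ge3$ in $A_0$ belongs to $C\setminus\{0,1\}$.

\begin{lemma}\label{lem2}
The numbers $\nu_j$, $\ell_{kj}$ are distinct. Up to reversal, the only non-trivial three-term progressions in $A$ which meet $B$ are $(\nu_k,\nu_j,\ell_{kj})$ and $(0,\ell/2,\ell)$ with $\ell\in B_0$.
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_n$ be the basis of $\mathbb Z^{n+1}$. Represent the element $2\nu_j-\nu_k$ of $B$ by the vector $2e_j-e_k$, where $j=k$ gives $\nu_k$. A sum $\sum t_j16^{j+1}$ with integers $|t_j|\le6$ vanishes only if all $t_j=0$. Hence, equalities and progressions among these numbers are the same as among the vectors, and the numbers are distinct. The ends of a progression of vectors are congruent modulo $2$, so they are $2e_j-e_k$ and $2e_{j'}-e_k$ with $j\ne j'$. The middle term $e_j+e_{j'}-e_k$ must have at most two non-zero entries, so $k\in\{j,j'\}$. This gives the progressions of the first type.

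Now let $c<b<a$ be any progression which meets $B$. As $C$ lies below $2^{L-1}+D$, we have $a\in B$. If $b\in B$, then $c>2^L-D$, so $c\in B$, and this case is done. If $b\in C$, then $b\ge a/2>2^{L-1}$, and \eqref{anc} gives $b=\ell/2$ for some $\ell\in B_0$. Then $c=\ell-a$ is an element of $C$ which is less than $D$ and divisible by $16$. Hence $c=0$ and $a=\ell$.
\end{proof}

The next lemma locks the phases of all elements of $A_0$.

\begin{lemma}\label{lem3}
Fix numbers $\rho_\ell\ge0$ and phases $\bar y_\ell\in\T$ for $\ell\in B_0$. Consider the resonant system on $A_0$ with the masses
$$
m_0=m_1=1,\qquad m_a=\mu\quad(a\in C\setminus\{0,1\}),\qquad m_\ell=\mu\rho_\ell\quad(\ell\in B_0).
$$
For small $\mu>0$ and suitable $s_a$, it has a hyperbolic sink $y^\mu$ which is a principal manifold, and $y^\mu_\ell\to\bar y_\ell$ as $\mu\to0$ for all $\ell\in B_0$.
\end{lemma}

\begin{proof}
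A term of \eqref{Ra} is $O(\mu^2)$ unless $b$ or $c$ belongs to $\{0,1\}$. Since all elements of $A_0$ are non-negative, we obtain
$$
R_0=-\frac\mu2\cos y_2+O(\mu^2),\qquad R_1=O(\mu^2),\qquad R_2=\frac12\cos y_2+O(\mu^2),
$$
$$
R_a=\mu\gamma_a\cos(y_a-2y_{a^*})+O(\mu^2)\quad(a\ge3),\qquad \gamma_a=\frac1{2(a-a^*)}>0.
$$
Take $s_2=0$ and $s_a=-\mu\gamma_a\cos\psi_a$ for $a\ge3$, with $\psi_a\in(0,\pi)$ to be chosen.

At $\mu=0$, the system is $\dot y_2=\frac12\cos y_2$, $\dot y_a=0$ for $a\ge3$. The torus $\{y_2=\pi/2\}$ is principal of any order. On its continuation for small $\mu>0$, the field divided by $\mu$ tends, in any prescribed $C^r$-norm, to
\begin{equation}\label{tri}
\dot y_a=\gamma_a\bigl(\cos(y_a-2y_{a^*})-\cos\psi_a\bigr)\quad(a\ge3),\qquad y_2=\pi/2.
\end{equation}
This system is triangular, because $a^*<a$. For a fixed $y_{a^*}$, the equation for $y_a$ has one hyperbolic sink and one hyperbolic source on the circle. By induction on $a$, the chain recurrent set of \eqref{tri} consists of the equilibria $y_a=2y_{a^*}\pm\psi_a$. All of them are hyperbolic, and the only sink corresponds to the choice of all plus signs. By Lemma \ref{lem1}(b),(c), its continuation $y^\mu$ is principal.

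At the sink of \eqref{tri}, we have $y_\ell=4y_{\ell^{**}}+2\psi_{\ell^*}+\psi_\ell$ for $\ell\in B_0$. The parents $\ell^*=\ell/2$ are distinct and exceed all grandparents. So we may first fix all other $\psi_a$, which determines the values $y_{\ell^{**}}$, and then choose the pairs $(\psi_{\ell^*},\psi_\ell)$ independently. Since $2\psi_{\ell^*}+\psi_\ell$ runs over $(0,3\pi)$, we can make $y_\ell=\bar y_\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
The set of realized fields is closed, so we may assume that all $c_{kj}>0$. Apply Lemma \ref{lem3} with
$$
\rho_{\nu_0}=0,\quad \bar y_{\nu_0}=0,\qquad \rho_{\ell_{kj}}=2|\nu_k-\nu_j|\,c_{kj},\qquad
\bar y_{\ell_{kj}}=\begin{cases}\alpha_{kj}&\text{if } k>j,\\ \alpha_{kj}+\pi&\text{if } k<j.\end{cases}
$$
Keep the resulting $s_a$, and pass from $A_0$ to $A$ by giving the mass $\kappa\ge0$ to each of $\nu_0,\dots,\nu_n$. Write $x_k=y_{\nu_k}$ for $k\ge1$, and let $y$ stand for the remaining variables. By Lemma \ref{lem2}, $R_{\nu_k}=\kappa\mu W_k$ for $k\ge1$, where
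$$
W_k(x,y)=\sum_{j\ne k}{\rm sign}(k-j)\,c_{kj}\cos\bigl(x_k+y_{\ell_{kj}}-2y_{\nu_j}\bigr).
$$
By the same lemma, the only other terms which contain $x$ occur in the functions $R_{\ell_{kj}}$, and they have the factor $m_{\nu_j}m_{\nu_k}=\kappa^2$. So system \eqref{res} takes the form
\begin{equation}\label{skew}
\begin{aligned}
\dot y&=Y^\kappa(y)+\kappa'\,T(x,y),\\
\dot x_k&=s_{\nu_k}+q_k^\kappa(y)+\kappa\mu\,W_k(x,y),
\end{aligned}
\qquad\qquad \kappa'=\kappa^2.
\end{equation}
Here $Y^\kappa$ is the resonant system on $A_0$, the function $T$ is smooth and independent of $\kappa$, and $q_k^\kappa=-(1-\nu_k)R_0-\nu_kR_1$.

Fix $r$ and a small $\mu$. Let $y^{\mu,\kappa}$ be the sink of $Y^\kappa$ which continues $y^\mu$, and put
$$
s_{\nu_k}=\kappa\mu\,\sigma_k-q_k^\kappa(y^{\mu,\kappa}).
$$
For the moment, regard $\kappa$ and $\kappa'$ as independent parameters. At $\kappa=\kappa'=0$, system \eqref{skew} is a skew product over $Y^0$ which acts by translations in $x$. Its chain recurrent set projects into that of $Y^0$. Multiplying an invariant manifold of $Y^0$ by $\T^n$ does not change its normal bundle, and adds at most a factor linear in $t$ to the tangential growth. Therefore, $\{y^\mu\}\times\T^n$ is principal of any order.

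For small $\kappa,\kappa'$, this torus continues to a principal manifold $y=h(x;\kappa,\kappa')$ with $h\in C^{r+2}$. At $\kappa'=0$, the torus $y=y^{\mu,\kappa}$ is invariant, so $h(x;\kappa,0)\equiv y^{\mu,\kappa}$. Hence $h(x;\kappa,\kappa^2)=y^{\mu,\kappa}+O(\kappa^2)$ in $C^{r+1}$, and the system on this manifold is
$$
\dot x_k=\kappa\mu\,\bigl(\sigma_k+W_k(x,y^\mu)\bigr)+O(\kappa^2).
$$
As $\mu\to0$, the expression in brackets tends to the right-hand side of \eqref{net} in $C^\infty$. Choosing first $\mu$ and then $\kappa>0$ small, we obtain the required realization. All masses are then positive.
\end{proof}

\section{Universality of the networks}\label{sec5}

Next, we show that networks \eqref{net} realize every smooth vector field on a closed manifold. Since a node acts on the others through its doubled phase, it is convenient to pass through an intermediate class. We call a smooth field $U$ on $\T^d$ {\it admissible} if, for each $k$, the function $U_k-1$ changes sign under $x_k\mapsto x_k+\pi$ and is $\pi$-periodic in the other variables.

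\begin{proposition}\label{prop3}
Networks realize every admissible field.
\end{proposition}

\begin{proof}
For $\sigma\in\R$ and $w\in\mathbb C^d$ with $|\sigma|+\sum|w_j|<1$, put $P(x;w)=1+\sum_jw_je^{2ix_j}$. Then $|P|>|\sigma|$. For each $x$, the equation $\dot h=\sigma+{\rm Im}(Pe^{-ih})$ has exactly two equilibria on the circle: a hyperbolic source and the hyperbolic sink $h=\arg P+\arcsin(\sigma/|P|)$. At the sink,
$$
e^{2ih}=E(x;\sigma,w):=\frac P{\bar P}\,\exp\Bigl(2i\arcsin\frac\sigma{|P|}\Bigr).
$$
Take finitely many such pairs $(\sigma^l,w^l)$ and arbitrary $v_{kl}\in\mathbb C$. The system
$$
\begin{aligned}
\dot h_l&=\sigma^l+{\rm Im}\bigl(P(x;w^l)\,e^{-ih_l}\bigr),\\
\dot x_k&=\eta\,\Bigl(1+{\rm Im}\sum_lv_{kl}\,e^{i(2h_l-x_k)}\Bigr)
\end{aligned}
$$
is a network in the variables $(x,h)$. At $\eta=0$, its chain recurrent set consists of the tori on which each $h_l$ is at its sink or at its source. The torus of sinks is principal of any order. Letting $\eta\to+0$, we see that networks realize all fields
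\begin{equation}\label{span}
\dot x_k=1+{\rm Im}\bigl(F_k(x)\,e^{-ix_k}\bigr),
\end{equation}
where $F_k$ belongs to the complex linear span of the functions $E(\cdot\,;\sigma,w)$. The same is then true for $F_k$ in the $C^\infty$-closure $\mathcal E$ of this span.

The space $\mathcal E$ contains all derivatives of $E$ with respect to the parameters, because they are limits of difference quotients (cf.\ \cite{LLPS93}). We have
$$
\partial_\sigma E|_{\sigma=0}=2i\,P^{1/2}\bar P^{-3/2}.
$$
Neither exponent is a non-negative integer. So, for any multi-indices $\alpha,\beta$, the derivative $\partial_w^\alpha\partial_{\bar w}^\beta$ of this function at $w=0$ is a non-zero multiple of $e^{2i(\alpha-\beta)\cdot x}$. Thus, $\mathcal E$ contains every smooth function which is $\pi$-periodic in each variable. If $U$ is admissible, then $F_k=i(U_k-1)e^{ix_k}$ is such a function, and \eqref{span} becomes $\dot x=U(x)$.
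\end{proof}

\begin{proposition}\label{prop4}
Admissible fields realize every smooth vector field $V$ on a closed manifold $M$.
\end{proposition}

\begin{proof}
Embed $M$ in the open unit ball of $\R^d$, with $d\ge\dim M+2$. Removing a thin open tubular neighborhood of $M$ from the closed ball, we obtain a connected cobordism from the boundary of the tube to the sphere. By \cite[Theorem 8.1]{M65}, it has a Morse function without critical points of index $0$ which is minimal on the boundary of the tube and maximal on the sphere.

Take the negative gradient of this function. Near the sphere, join it by convex interpolation to the field $-x$. Near the tube, join it in the same way to the linear contraction along the fibers. Both these fields decrease the function near the respective boundaries. We obtain a field $X^0$ on $\R^d$, equal to $-x$ for $|x|\ge1$, for which $M$ is a normally attracting manifold of equilibria. The only other chain recurrent points are finitely many hyperbolic equilibria, none of which is a sink.

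Extend $V$ to a field $\tilde V$ supported in the tube, and put $X^\eta=X^0+\eta\tilde V$ for $0\le\eta\le1$. After a linear scaling of $x$, we may assume that $H(x)=X^\eta(x)+x$ is supported in $|x|\le1/10$ and that $|H|\le1$.

Choose a smooth function $u\le1$ on $[-\pi/2,\pi/2]$ which equals $1$ near the endpoints, equals $-x$ for $|x|\le1/10$, and has exactly one more zero $q\in(1/10,\pi/2)$, with $u'(q)>0$. Extend it to $\T$ by $u(x+\pi)=2-u(x)$; this creates no new zeros. The field
$$
U_k(x)=u(x_k)+\sum_{e\in\{0,1\}^d}(-1)^{e_k}H_k(x-\pi e)
$$
is admissible, and it coincides with $X^\eta$ in the cube $[-1/10,1/10]^d$.

Let $x_k\notin[-1/10,1/10]$. Then the sum, which has at most one non-zero term, can be non-zero only if $|x_k-\pi|\le1/10$. In that interval $u>1$. So $U_k(x)$ has the same sign as $u(x_k)$. It follows that every coordinate of a chain recurrent point either equals $q$ or lies in $[-1/10,1/10]$.

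Near an invariant torus $\{x_k=q\}$, the field is the product $\dot x_j=u(x_j)$. The chain recurrent points on this torus are therefore hyperbolic equilibria from $\{0,q\}^d$, and each of them has an unstable direction. All other chain recurrent points lie in the cube. Thus, $M$ is principal of any order at $\eta=0$. For small $\eta>0$ it remains invariant, it is principal of any prescribed order, and the field on it is $\eta V$.
\end{proof}

\section{Existence of chaotic attractors}\label{sec6}

We can now prove the results on finitely many oscillators.

\begin{proof}[Proof of Theorem \ref{th1}]
Fix a parity. By Propositions \ref{prop2}, \ref{prop3}, \ref{prop4} and transitivity, there is a resonant system $Y$, with positive masses and with $|A|$ of this parity, which has a principal manifold $\iota(M)$ of order $r+1$ such that
\begin{equation}\label{approx}
\|c^{-1}\iota^*Y-V\|_{C^r}<\delta\qquad\text{for some } c>0.
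\end{equation}
Multiplying all $m_a$ by $t$ and all $s_a$ by $t^2$ multiplies $Y$ by $t^2$. So we may assume that $\sum m_a=1$.

Every large $N$ of the chosen parity is a sum of odd positive integers $N_a$, $a\in A$, with $|N_a-m_aN|\le|A|$. Indeed, round all but one of the numbers $m_aN$ to a nearest odd integer; the remaining $N_a$ is then odd too. By Lemma \ref{lem1}(b), for large $N$ we can replace $m_a$ by $N_a/N$ and keep \eqref{approx}.

For small $\eps$, Proposition \ref{prop1} gives a principal manifold $\mathcal M$ on which \eqref{copy} holds with $\tau=c\eps^2<\delta$. With $\eps$ fixed, both properties persist under small changes of $\omega\in\R^N$. By Lemma \ref{lem1}(a), $\mathcal M$ attracts almost every trajectory. Since $\dot\varphi$ is close to $1$, it is exponentially stable in the original time as well. Finally, a scaling of time multiplies $K$ and $\omega$ by a common factor, so any $K>0$ can be obtained. The two parities together cover all large $N$.
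\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\mathcal P$ be the Poincar\'e map on the global cross-section $\{\varphi=0\}$, and let $\mathcal M_0=\mathcal M\cap\{\varphi=0\}$. By \eqref{copy}, the restriction of $\mathcal P^{\lfloor1/(2\pi\tau)\rfloor}$ to $\mathcal M_0$ tends in $C^1$ to the time-one map of $V$ as $\delta\to0$.

(1) Let $V$ be the suspension of a hyperbolic automorphism of $\T^{2d_u}$ with $d_u$ expanding eigenvalues. Its time-one map has a dominated splitting $E^u\oplus E^{cs}$, where $E^u$ is uniformly expanded and $\dim E^u=d_u$. This property is $C^1$-open, so for small $\delta$ it holds for an iterate of $\mathcal P$ on $\mathcal M_0$. Adding the contracted normal directions to $E^{cs}$, we obtain a dominated splitting of the tangent bundle of the cross-section along $\mathcal M_0$.

Hence, some iterate of $\mathcal P$ has a strictly invariant and uniformly expanded cone field around $E^u$. By continuity, the cone field extends with the same properties to a neighborhood of $\mathcal M_0$. Almost every orbit eventually stays in this neighborhood, so it has a $d_u$-dimensional space of vectors which grow at a uniform exponential rate. The return times are bounded, and the same conclusion follows for the flow. Finally, a further iterate stretches every curve of a fixed small length tangent to the cones over two separated curves of the same length. This gives $2^j$ separated orbit segments of length $j$, so the topological entropy is positive.

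(2) It is proved in \cite{CTZ18} that, for an open set of $(\alpha,\lambda)$, the Shimizu-Morioka system
$$
\dot x=y,\qquad \dot y=x(1-z)-\lambda y,\qquad \dot z=-\alpha z+x^2
$$
has a Lorenz attractor in a bounded, strictly forward-invariant domain, and is pseudohyperbolic there. The latter means that there is an invariant dominated splitting into a uniformly contracted line field and a plane field in which areas are uniformly expanded. By \cite{TS08}, a map which has an iterate $C^1$-close to the time-one map of this flow also has a pseudohyperbolic attractor in this domain. This is what is called a discrete Lorenz attractor \cite{CTZ18}. We cut off the system outside a large ball and apply Theorem \ref{th1} to the resulting field on $S^3$. The directions normal to $\mathcal M_0$ are contracted more strongly than the tangent ones, so they only enlarge the strongly contracted bundle.
\end{proof}

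{\bf Remark 1.} {\it The argument of item {\rm (2)} applies to any pseudohyperbolic attractor of a flow. In particular, the Sim\'o angels of \cite{KKST24} give discrete Sim\'o angels in the Kuramoto model.}

\section{Collective chaos in the continuum limit}\label{sec7}

In this section, we show that the cluster torus survives when each group is given a small spread of frequencies, and that the allowed spread does not depend on the number of oscillators.

We use the persistence theorem of \cite{BLZ98} in the attracting case. It states that a smooth, compact, connected, normally attracting invariant manifold of a $C^1$ semiflow in a Banach space persists under $C^1$-small perturbations as a $C^1$-close normally attracting manifold. The new manifold is the limit of the forward images of the old one under the perturbed semiflow. Angular variables are included in this setting by adding contracted radial ones.

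\begin{proof}[Proof of Theorem \ref{th3}]
Take the set $A$ and the masses $m_a$ from the proof of Theorem \ref{th1}, with $r=1$ and one fixed $N$. Let $K=\eps$, and let $\omega_a$ be the frequencies \eqref{par}. The system on the cluster torus is
\begin{equation}\label{clu}
\dot\theta_a=\omega_a+\eps\sum_bm_b\sin(\theta_b-\theta_a).
\end{equation}
For all small $\eps$, it has a normally attracting manifold $\mathcal M$ which carries a $(1,\delta)$-copy of $V$. The coordinates $p,\varphi$ are restrictions of $C^2$ functions defined near $\mathcal M$. Therefore, every rotation-invariant $C^1$-small perturbation of \eqref{clu} has such a manifold too. So it is enough to find a normally attracting torus which carries such a perturbation.

We need two estimates. By \eqref{nf}, system \eqref{clu} is conjugate to $\dot\vartheta_a=a+O(\eps^2)$, so its tangent vectors grow at a rate $O(\eps^2)$ in both directions of time. Next, put
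$$
\lambda_a=\eps\sum_bm_b\cos(\theta_b-\theta_a).
$$
Since $\frac d{dt}\sin(\theta_b-\theta_a)=(b-a)\cos(\theta_b-\theta_a)+O(\eps)$, along any solution we have
\begin{equation}\label{rate}
\int_0^t\lambda_a\,dt=\eps m_at+O(\eps)+O(\eps^2t).
\end{equation}
We fix $\eps$ so small that the rates in \eqref{rate} are positive and exceed the tangential growth rate.

(1) Let $J_a=[\omega_a-\delta_1,\omega_a+\delta_1]$. Identify each set $\{\xi:\omega(\xi)\in J_a\}$, equipped with its normalized measure, with $[0,1]$. On this set, write the frequencies as $\omega_a+\eta_a(\xi)$ and the phases as $\theta_a+w_a(\xi)$, where $\theta_a\in\T$ and $w_a\in L^\infty[0,1]$ is small and has zero mean. Then \eqref{cont} becomes a smooth differential equation for $(\theta_a,w_a)$ in a space which does not depend on $g$. It depends smoothly on the parameters $\eta_a\in L^\infty$ and $g(J_a)$.

For $\eta_a=0$ and $g(J_a)=m_a$, the torus $w=0$ is invariant and carries system \eqref{clu}. As the $w_a$ have zero mean, they do not change $Z$ to first order, and the normal linearization is $\dot w_a=-\lambda_aw_a$. By \eqref{rate}, the torus is normally attracting. For small $\delta_1$, it therefore continues to a $C^1$-small graph $w=h(\theta)$, which is rotation-invariant by uniqueness. The system on this graph is $C^1$-close to \eqref{clu}, as required.

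In the case of system \eqref{KM}, the step functions form a closed invariant subspace which contains the torus $w=0$. This subspace contains the forward images of the torus, and hence their limit. So the same $\delta_1$ works for every number of oscillators.

(2) At $\Delta=0$, system \eqref{OA} has the invariant torus $z_a=e^{i\theta_a}$, and it carries system \eqref{clu}. Moreover,
$$
\frac d{dt}\bigl(1-|z_a|^2\bigr)=-\eps\,{\rm Re}(\bar Zz_a)\bigl(1-|z_a|^2\bigr)+2\Delta|z_a|^2,
$$
and $\eps\,{\rm Re}(\bar Zz_a)=\lambda_a$ on the torus. So the torus is normally attracting and persists for small $\Delta>0$. For such $\Delta$, the field points strictly inside the unit polydisc on its boundary. Hence the continued torus lies in the region $|z_a|<1$.

It remains to check the claim about the order parameter. In either case, map the initial point $\theta$ on the continued torus to the numbers
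$$
\frac1{2\pi}\int_0^{2\pi}Z(t)\,e^{-iat}dt,\qquad a\in A.
$$
If $\eps$ and then $\delta_1$ are small enough, this map is $C^1$-close to the embedding $\theta\mapsto(m_ae^{i\theta_a})_{a\in A}$, so it is an embedding too. A scaling of time gives the theorem for any $K>0$.
\end{proof}

\end{document}
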